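# Banach spaces of every density with the scalar-plus-compact property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that for every infinite cardinal $\lambda$ there is a Banach space of density $\lambda$, with the Schur property, on which every operator is a scalar multiple of the identity plus a compact operator. In particular, there are arbitrarily large indecomposable Banach spaces. This was previously known only under GCH.

## 1. Introduction

A Banach space has the *scalar-plus-compact property* if every bounded operator on it has the form $c\,\mathrm{Id}+K$ with $K$ compact. It is *indecomposable* if it is not the direct sum of two infinite-dimensional closed subspaces.

### Previous results

* Gowers and Maurey [GM] constructed the first infinite-dimensional indecomposable space. Argyros and Haydon [AH] constructed the first with the scalar-plus-compact property. Their space is separable, as are later examples such as [MPS, AM]. See [LS, §1.1] for a recent account.
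* Nonseparable spaces on which every operator is a scalar plus an operator of *separable range* were constructed by Shelah [S2] under $\diamondsuit$, and in ZFC by Shelah–Steprāns [SS] and Wark [W].
* In ZFC, indecomposable spaces were known in densities up to $\mathfrak c=2^{\aleph_0}$; see [K1]. Koszmider [K2] obtained a larger one by forcing.
* Koszmider, Shelah and Świętek [KSS] proved **under GCH** that there are arbitrarily large indecomposable spaces. They left open whether GCH can be removed.

Two questions discussed in [KSS] therefore had only consistent negative answers.

1. (Johnson–Lindenstrauss) Does every infinite-dimensional Banach space have an infinite-dimensional complemented subspace of density at most $\mathfrak c$?
2. (Argyros) Is there an upper bound on the densities of indecomposable spaces?

### New results

**Main Theorem (ZFC).** *For every infinite cardinal $\lambda$, over either the real or the complex field, there is a Banach space of density $\lambda$ with the Schur property and the scalar-plus-compact property.*

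If $P=c\,\mathrm{Id}+K$ is a projection on such a space, then $c\in\{0,1\}$, so $P$ or $\mathrm{Id}-P$ has finite rank.

**Corollary.** *In ZFC there is an indecomposable Banach space of every infinite density. Questions 1 and 2 both have negative answers.*

To our knowledge, these are the first nonseparable spaces with the scalar-plus-compact property under any set-theoretic hypothesis. The Schur property also appears to be new for such spaces, even when $\lambda=\aleph_0$. The theorem answers [SZ, Question 2.6] as well, since a one-dimensional Calkin algebra has the ball covering property. The spaces of [KSS] have the form $C(K)$. Ours do not, and we make no claim about that class.

### Method

In one case of Lemma 2.1 we use Shelah's revised GCH ([S3], reproved in [S4]): it supplies, in ZFC, a small family that catches a piece of every large set. We use only its simplest form, not the "finitely many exceptions" refinement of [S4]. In §2 such a family together with ladder systems yields large families of $\ell_1$-spaces with operators, with severely restricted maps between them. Building rigid families from stationary sets goes back to [S1], and encoding operators by distinguished subspaces is familiar from Corner's work on modules.

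In §§3–4 we transfer such rigidity to a Banach space with no extra structure. The quotients used are variants of the Kisliakov–Bourgain–Pisier pushouts [BP, LA]. We test operators against spaces $\ell_{p_k}^{n_k}$ with $p_k\to2$, a device familiar from work of Johnson and Szankowski. Section 5 completes the proof. Its separable case uses a tree coding in the spirit of Maurey and Rosenthal [MR].

### Quoted results and conventions

Besides textbook facts, we use the following.

* **Revised GCH** ([S3], reproved in [S4, §1]). For every $\kappa\ge\beth_\omega$ there are an infinite regular $\chi<\beth_\omega$ and a family $\mathcal P$ of at most $\kappa$ subsets of $\kappa$ such that every subset of $\kappa$ of size $\chi$ is a union of fewer than $\chi$ members of $\mathcal P$.
* **Lewis's theorem** [L]. For $1<p<2$, every $m$-dimensional subspace of $\ell_p$ has Banach–Mazur distance at most $m^{1/p-1/2}$ from $\ell_2^m$.
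* **Khintchine's inequality.** For independent uniform signs $\epsilon_i$, we have $(\sum a_i^2)^{1/2}\le\sqrt2\,\mathbb E|\sum\epsilon_ia_i|$.

Scalars are real until the last paragraph. We write $S\approx S'$ if $S-S'$ is compact. In $\ell_1(I)$, the unit vectors are $e_i$, and $P_A$ is the coordinate projection onto $\ell_1(A)$.

An operator $S$ defined on $\ell_1(I)$ has norm $\sup_i\|Se_i\|$, and it is compact exactly when $\{Se_i:i\in I\}$ is relatively compact. Compact sets lift through quotient maps. Hence a compact operator from $\ell_1(I)$ into a quotient of $X$ lifts to a compact operator into $X$.

## 2. Separated families

A *system* is a set $R$ with a base point $o$ and a sequence $(a_n)$ of contractions on $\ell_1(R)$. Its *size* is $|R|$. A *morphism* from $(R,o,(a_n))$ to $(R',o',(a'_n))$ is a bounded operator $S:\ell_1(R)\to\ell_1(R')$ with $Sa_n=a'_nS$ for all $n$. Its *value* is $(Se_o)(o')$.

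An indexed family of systems is *separated* if every morphism between members with different indices has value $0$. When a family is defined by countable lists of operators, the lists are enumerated in the same way for all members.

**Lemma 2.1.** *Let $\kappa$ be regular and uncountable, with $\kappa>\beth_\omega$ or $\kappa^{\aleph_0}=\kappa$. There is a set $\Lambda$ of at most $\kappa$ injective sequences $\omega\to\kappa$ such that every subset of $\kappa$ of size $\kappa$ contains the range of a member of $\Lambda$.*

*Proof.* If $\kappa^{\aleph_0}=\kappa$, take all injective sequences. Otherwise take $\chi$ and $\mathcal P$ from the revised GCH, and choose one injective sequence in each infinite member of $\mathcal P$. A set of size $\chi$ is not a union of fewer than $\chi$ finite sets, so it contains an infinite member of $\mathcal P$. ∎

**Lemma 2.2.** *For $\kappa$ as in Lemma 2.1, there is a separated family of $2^\kappa$ systems of size $\kappa$.*

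*Proof.* For each $\delta<\kappa$ of cofinality $\omega$, fix a strictly increasing sequence $s_\delta$ with supremum $\delta$. By Solovay's theorem, these ordinals split into stationary sets $A_{\xi,i}$, for $\xi<\kappa$ and $i<2$. Consider the $2^\kappa$ sets $\bigcup_\xi A_{\xi,x(\xi)}$, for $x:\kappa\to2$. If $A\ne A'$ are two of them, then $A\setminus A'$ is stationary.

For each such $A$, put
$$R_A=\{o\}\sqcup\kappa\sqcup\Lambda\sqcup\widetilde A,$$
where $\widetilde A=\{\tilde\delta:\delta\in A\}$ is a copy of $A$. The operators of the system are:

* the projections $P_\kappa$, $P_\Lambda$ and $P_{\widetilde A}$;
* the operator $\sigma$ sending every unit vector to $e_o$;
* for each $n$, the operator $b_n$ with $b_ne_s=e_{s(n)}$ for $s\in\Lambda$, with $b_ne_{\tilde\delta}=e_{s_\delta(n)}$, and vanishing on the other unit vectors.

Suppose that $A\neq A'$ and that $S$ is a morphism from $R_A$ to $R_{A'}$ with value $c\ne0$. Since $S$ intertwines $\sigma$, we have $Se_o=ce_o$. For $\alpha<\kappa$, the vector $\mu_\alpha=Se_\alpha$ lies in $\ell_1(\kappa)$ and has coordinate sum $c$. Thus
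$$\|\mu_\alpha\|\ge|c|.\tag{1}$$

For $s\in\Lambda$ and $\beta<\kappa$, dominated convergence gives
$$\mu_{s(n)}(\beta)=\sum_{s'\in\Lambda:\ s'(n)=\beta}(Se_s)(s')\longrightarrow0,$$
because every $s'$ is injective. By Lemma 2.1, each set $\{\alpha:|\mu_\alpha(\beta)|\ge1/m\}$ therefore has size less than $\kappa$. Hence $\{\alpha:\mu_\alpha(\beta)\ne0\}$ is bounded in $\kappa$. The support of each $\mu_\alpha$ is countable, so it is bounded too. Consequently there is a club $D\subseteq\kappa$ such that
$$\gamma\in D,\ \ \mu_\alpha(\beta)\ne0\quad\Longrightarrow\quad(\alpha<\gamma\iff\beta<\gamma).$$

Choose a limit point $\delta$ of $D$ in $A\setminus A'$, and let $M_n$ be the support of $\mu_{s_\delta(n)}$. For every $\gamma<\delta$ we have $M_n\subseteq[\gamma,\delta)$ for all large $n$. Each $\delta'\in A'$ differs from $\delta$, so $s_{\delta'}(n)\notin M_n$ for all large $n$. Since $Se_{\tilde\delta}\in\ell_1(\widetilde{A'})$, dominated convergence gives
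$$\|\mu_{s_\delta(n)}\|\le\sum_{\delta'\in A':\ s_{\delta'}(n)\in M_n}|(Se_{\tilde\delta})(\widetilde{\delta'})|\longrightarrow0.$$
This contradicts (1). ∎

**Proposition 2.3.** *For every infinite $\lambda$ there is a separated family of $\lambda$ systems, each of size at most $\lambda$.*

*Proof.* We use induction on $\lambda$.

* If $\lambda\le\mathfrak c$, take one-point systems whose first operators are distinct scalars in $[0,1]$.
* If $\beth_n<\lambda\le\beth_{n+1}$ with $1\le n<\omega$, apply Lemma 2.2 to $\kappa=\beth_n^+$. Here $\kappa^{\aleph_0}=\kappa\le\lambda\le2^\kappa$.
* If $\lambda>\beth_\omega$ is regular, apply Lemma 2.2 to $\kappa=\lambda$.

In the remaining cases $\lambda$ is singular. For systems $R,R'$, define a system $R*R'$ on $R\sqcup R'$, with base point $o\in R$ and operators
$$P_R,\qquad a_n\oplus a'_n\ \ (n<\omega),\qquad x\mapsto x(o)e_{o'}.$$
A morphism $R_1*R'_1\to R_2*R'_2$ is a direct sum of morphisms $R_1\to R_2$ and $R'_1\to R'_2$. The last operator forces all three to have the same value.

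Write $\lambda=\sup_{i<\operatorname{cf}\lambda}\lambda_i$ with infinite cardinals $\lambda_i<\lambda$. By induction, take separated families $(R_i)_{i<\operatorname{cf}\lambda}$ and, for each $i$, $(R_{i,j})_{j<\lambda_i}$. The systems $R_i*R_{i,j}$ form the required family. ∎

## 3. Analytic tools

### Finite-dimensional estimates

Let $Z(n)=\ell_\infty(\{-1,1\}^n)$. The coordinate functions $r_1,\dots,r_n$ are isometrically equivalent to the unit vector basis of $\ell_1^n$. Let $E(n)$ be their span.

**Lemma 3.1.**

(a) *Every operator $v$ from $E(n)$ into a Hilbert space extends to $Z(n)$ with the same norm.*

(b) *If $1<p<2$ and $\Theta:Z(n)\to\ell_p^n$ is an operator, then*
$$\frac1n\sum_{i=1}^n|(\Theta r_i)_i|\le\sqrt2\,n^{1/2-1/p}\|\Theta\|.$$

*Proof.* Both facts are classical.

(a) We may assume that the Hilbert space is finite-dimensional and $\|v\|=1$. By convexity, we may assume that every $v_i=vr_i$ is a unit vector. For a standard Gaussian vector $g$, set
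$$\tilde vz=\sqrt{\pi/2}\;\mathbb E\big[z(\operatorname{sgn}\langle g,v_1\rangle,\dots,\operatorname{sgn}\langle g,v_n\rangle)\,g\big].$$
Then $\tilde vr_i=v_i$. Also $\|\tilde v\|\le1$, since $\mathbb E|\langle g,y\rangle|=\sqrt{2/\pi}\,\|y\|$.

(b) Let $\nu_i\in\ell_1(\{-1,1\}^n)$ represent the $i$-th coordinate of $\Theta$. By the Cauchy–Schwarz and Khintchine inequalities,
$$\sum_i|\nu_i(r_i)|\le\sqrt n\sum_t\Big(\sum_i\nu_i(t)^2\Big)^{1/2}\le\sqrt{2n}\;\mathbb E\Big\|\sum_i\epsilon_i\nu_i\Big\|\le\sqrt{2n}\;n^{1-1/p}\|\Theta\|.\qquad∎$$

Put $n_0=1$. For $k\ge1$, successively choose $\eta_k$, then $p_k\in(1,2)$, then $n_k>n_{k-1}$, so that
$$\eta_k=\frac1{16n_{k-1}},\qquad n_{k-1}^{1/p_k-1/2}\le2,\qquad \eta_k\,n_k^{1/p_k-1/2}\ge k.\tag{2}$$
Let $Y_k=\ell_{p_k}^{n_k}$.

**Lemma 3.2.** *If $j\ne k$, every operator $v:E(n_j)\to Y_k$ with $\|v\|\le\eta_jt$ has an extension to $Z(n_j)$ of norm at most $t/8$.*

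*Proof.* If $j<k$, the range of $v$ is $2$-isomorphic to a Hilbert space, by Lewis's theorem and (2). Lemma 3.1(a) gives an extension of norm at most $2\eta_jt\le t/8$. If $j>k$, extend each coordinate by Hahn–Banach. The resulting norm is at most $n_k\eta_jt\le t/16$. ∎

### Presentations

A *presentation* consists of:

* an $\ell_1$-sum $W=(\bigoplus_bZ_b)_1$ of finite-dimensional spaces, called *blocks*;
* a subspace $E=(\bigoplus_bE_b)_1$ with $E_b\subseteq Z_b$;
* an operator $U:E\to W$ with $\|U\|\le1/8$.

The subspace $N=\{e-Ue:e\in E\}$ is closed. Let $q:W\to W/N$ be the quotient map.

We construct operators on $W/N$ as follows. Let $\Phi_0:W\to Y$ be a contraction vanishing on $E$. Suppose we can recursively extend $\Phi_mU:E\to Y$ to $\Phi_{m+1}:W\to Y$ with $\|\Phi_{m+1}\|\le8^{-m-1}$. It suffices to do this on each block separately. Then $\sum_m\Phi_m$ vanishes on $N$, so it equals $\Phi q$ for an operator $\Phi:W/N\to Y$ satisfying
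$$\|\Phi q-\Phi_0\|\le1/7,\qquad\|\Phi\|\le2.\tag{3}$$
We call $\Phi$ a *correction* of $\Phi_0$. If $Y=\mathbb R$, a correction always exists, by Hahn–Banach.

**Lemma 3.3.** *Let $(y_n)$ be a bounded sequence in $W/N$ with no convergent subsequence. After passing to a subsequence, there are $\rho>0$, pairwise disjoint finite sets $B_n$ of blocks, and $u_n\in W$, $f_n\in W^*$ supported on $B_n$, such that $(y_n-qu_n)$ converges and*
$$\|u_n\|\ge\rho,\qquad\|f_n\|\le1,\qquad f_n|_E=0,\qquad f_n(u_n)\ge\|u_n\|/2.$$
*Moreover, $W/N$ has the Schur property.*

*Proof.* Choose lifts $z_n$ of $y_n$ with $\|z_n\|-\|y_n\|\to0$. Only countably many blocks are involved, so we may assume that $z_n$ converges blockwise to some $z\in W$. A gliding hump argument gives a further subsequence and disjoint finite sets $B_n$ such that the part of $z_n-z$ outside $B_n$ tends to $0$ in norm.

Let $u_n$ be the restriction of $z_n$ to $B_n$. Then $z_n-z-u_n\to0$, so $y_n-qu_n\to qz$. Since $(y_n)$ has no convergent subsequence, $\liminf\|u_n\|>0$.

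The distance $d_n$ from $u_n$ to $E$ is attained at some $t_n\in E$ supported on $B_n$, and $\|t_n\|\le2\|u_n\|$. The vector $z_n-t_n+Ut_n$ also lifts $y_n$, so
$$\|y_n\|\le\|z_n\|-\|u_n\|+d_n+\|u_n\|/4.$$
Hence $d_n\ge\|u_n\|/2$ for all large $n$. Hahn–Banach, applied within the blocks of $B_n$, gives $f_n$.

If $W/N$ failed the Schur property, we could apply this to a normalized weakly null sequence $(y_n)$. Let $\Phi$ be a correction of the functional $\sum_n(-1)^nf_n$. By (3),
$$(-1)^n\Phi(qu_n)\ge(\tfrac12-\tfrac17)\|u_n\|\ge\rho/3.$$
Then $\Phi(y_n)$ does not converge, a contradiction. ∎

## 4. The transfer theorem

Fix the following data:

* sets $J\subseteq I$ with $|J|=|I|=\lambda\ge\aleph_0$;
* a countable family $\mathcal A$ of operators on $\ell_1(I)$;
* a family $\mathcal H$ of finite sequences of elements of $I$.

Let $S$ be an operator on $\ell_1(I)$. An *$\varepsilon$-configuration of length $n$* for $S$ consists of a sequence $(i_1,\dots,i_n)\in\mathcal H$ and pairwise disjoint sets $B_1,\dots,B_n\subseteq I$ such that:

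* $\|P_{B_m}Se_{i_m}\|\ge\varepsilon$ for every $m\le n$;
* each member of $\mathcal H$ has entries in at most one of the sets $B_m$.

Call $S$ *compatible* if:

**(C1)** $Sa\approx aS$ for every $a\in\mathcal A$;

**(C2)** for every $\varepsilon>0$ there is an $n\geq 1$ such that $S$ has no $\varepsilon$-configuration of length $n$.

**Theorem 4.1.** *Suppose that for every compatible $S$ there is a scalar $c$ such that $(S-c)P_J$ is compact. Then there is a Schur space of density $\lambda$ with the scalar-plus-compact property.*

### Construction

Without changing (C1), we may assume that all members of $\mathcal A$ have norm at most $1/8$ and that $\frac18\mathrm{Id}\in\mathcal A$. Let $I'$ be a disjoint copy of $I$, and write $x'\in\ell_1(I')$ for the copy of $x\in\ell_1(I)$. Put
$$L=\ell_1(I\sqcup I'),\qquad W=L\oplus_1\Big(\bigoplus_{k\ge1,\ \alpha<\lambda}Z_{k,\alpha}\Big)_1,\qquad E=\Big(\bigoplus_{k\ge1,\ \alpha<\lambda}E_{k,\alpha}\Big)_1.$$
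Here $E_{k,\alpha}\subseteq Z_{k,\alpha}$ is a copy of $E(n_k)\subseteq Z(n_k)$. We call $Z_{k,\alpha}$ a block of *type $k$*. The coordinates of $L$ are one-dimensional blocks.

Since $W$ has density $\lambda$, there is a surjective operator $h:\ell_1(\lambda)\to W$ with $\|h\|\le1/8$. Split $J=J_1\sqcup J_2$ into sets of size $\lambda$, and let $\iota_m:\ell_1(\lambda)\to\ell_1(J_m)$ be isometries induced by bijections. Let $\mathcal V$ be the following countable list of subspaces of $W$:
$$\ell_1(I),\qquad\ell_1(I'),\qquad\{x'-ax:x\in\ell_1(I)\}\ \ (a\in\mathcal A),\qquad V_m=(\iota_m-h)\ell_1(\lambda)\ \ (m=1,2).$$

Each $V\in\mathcal V$ is given in the form $\{x-\varphi x:x\in\ell_1(A)\}$, where $A\subseteq I\sqcup I'$ and $\varphi:\ell_1(A)\to W$ has norm at most $1/8$. So $V$ is closed and isomorphic to $\ell_1(A)$. Call the vectors $\frac12(e_i-\varphi e_i)$, for $i\in A$, the *generators* of $V$. They have norm at most $1$.

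Partition the positive integers into infinite sets $K_0$ and $K_V$, for $V\in\mathcal V$. To each block of type $k$, attach an $n_k$-tuple of vectors of $W$, allowing repetitions, as follows.

* If $k\in K_V$, the attached tuples run through all $n_k$-tuples of generators of $V$.
* If $k\in K_0$, they run through the zero tuple and all tuples $(e_{i_1},\dots,e_{i_{n_k}})$ with $(i_1,\dots,i_{n_k})\in\mathcal H$.

On a block of type $k$ with attached tuple $(w_i)$, define $Ur_i=\eta_kw_i$. Then $\|U|_{E_{k,\alpha}}\|\le\eta_k$, so $(W,E,U)$ is a presentation. Set
$$X=W/N.$$

By Lemma 3.3, $X$ has the Schur property. For $x\in L$ and $e\in E$,
$$\|x+e-Ue\|\ge\|x\|+\tfrac78\|e\|.$$
Thus $q$ is isometric on $L$, and we identify $L$ with $qL$. In particular, $X$ has density $\lambda$.

### Operators on $X$

**Lemma 4.2.** *Let $\Theta:X\to X'$ be an operator into a Banach space, let $C\subseteq X'$ be compact, and let $\varepsilon>0$. The following holds for all sufficiently large $k$. If $(w_i)$ is attached to a block of type $k$, if $x_1,\dots,x_{n_k}\in C$, and if $\Phi:X'\to Y_k$ has norm at most $2$, then*
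$$\min_{i\le n_k}\big|\big(\Phi(\Theta qw_i-x_i)\big)_i\big|<\varepsilon.$$

*Proof.* On the block in question, $qr_i=\eta_kqw_i$. Apply Lemma 3.1(b) to the restriction of $\Phi\Theta q$ to this block. By (2),
$$\frac1{n_k}\sum_i|(\Phi\Theta qw_i)_i|\le\frac{2\sqrt2\,\|\Theta\|}k.$$
Fix a finite $\varepsilon/4$-net $F$ for $C$. Since $\|y\|_1\le\sqrt{n_k}\,\|y\|$ for $y\in Y_k$,
$$\frac1{n_k}\sum_i|(\Phi x_i)_i|\le\frac\varepsilon2+\frac1{n_k}\sum_{z\in F}\|\Phi z\|_1\le\frac\varepsilon2+\frac2{\sqrt{n_k}}\sum_{z\in F}\|z\|.$$
For large $k$ the two bounds add up to less than $\varepsilon$. ∎

**Lemma 4.3.** *For every operator $T$ on $X$ and every $V\in\mathcal V$, the operator $Tq|_V$ is a compact perturbation of an operator with range in $qV$.*

*Proof.* Let $V$ be given by $A$ and $\varphi$. On $E_V=\ell_1(A)\oplus_1E$, define $U_V$ to be:

* $\varphi$ on $\ell_1(A)$;
* $0$ on $E_{k,\alpha}$ for $k\in K_V$;
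* $U$ on the remaining $E_{k,\alpha}$.

Then $(W,E_V,U_V)$ is a presentation. Since $UE_{k,\alpha}\subseteq V$ for $k\in K_V$, we have
$$\{e-U_Ve:e\in E_V\}=N+V.$$
In particular, $N+V$ is closed. Let $\pi:X\to X_V=W/(N+V)$ be the quotient map. Its kernel is $qV$.

We claim that $\pi Tq|_V$ is compact. Otherwise there are generators $v_n$ of $V$ such that $y_n=\pi Tqv_n$ has no convergent subsequence. Apply Lemma 3.3 in $X_V$ and pass to the resulting subsequence, obtaining $u_n$, $f_n$ and $\rho$. The vectors $x_n=y_n-\pi qu_n$ lie in a compact set $C$.

Let $k\in K_V$. The operator $\Phi_0=(f_1,\dots,f_{n_k}):W\to Y_k$ vanishes on $E_V$. It is a contraction because the $f_i$ have disjoint supports. It has a correction $\Phi:X_V\to Y_k$, since each recursive extension can be made block by block:

* on coordinates in $A$ there is nothing to extend, and $\|\varphi\|\le1/8$;
* on the other coordinates of $L$, and on blocks with type in $K_V$, use $0$;
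* all remaining blocks have type different from $k$, so Lemma 3.2 applies.

By (3), for every $i\le n_k$,
$$\big(\Phi(\pi Tqv_i-x_i)\big)_i=(\Phi\pi qu_i)_i\ge f_i(u_i)-\|u_i\|/7\ge\rho/3.$$
But $(v_1,\dots,v_{n_k})$ is attached to a block of type $k$. For large $k\in K_V$ this contradicts Lemma 4.2, proving the claim.

Since $V\cong\ell_1(A)$, the operator $\pi Tq|_V$ lifts to a compact operator $K:V\to X$. Then $Tq|_V-K$ has range in $qV$. ∎

*Proof of Theorem 4.1.* Let $T$ be an operator on $X$. By Lemma 4.3, there are operators $S$ and $S_1$ on $\ell_1(I)$ such that the maps
$$x\mapsto Tx-Sx,\qquad x\mapsto Tx'-(S_1x)'$$
are compact. We show that $S$ is compatible.

**Verification of (C1).** Let $a\in\mathcal A$. Lemma 4.3 gives an operator $S_a$ on $\ell_1(I)$ such that
$$x\mapsto T(x'-ax)-\big((S_ax)'-aS_ax\big)$$
is compact. Comparing the two components in $L$ gives $S_1\approx S_a$ and $Sa\approx aS_a$. Hence $Sa\approx aS_1$. The case $a=\frac18\mathrm{Id}$ gives $S\approx S_1$, and (C1) follows.

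**Verification of (C2).** Let $C$ be a compact set containing all $Te_i-Se_i$, for $i\in I$. Given $\varepsilon>0$, choose $k\in K_0$ large enough for Lemma 4.2 with $\Theta=T$. Suppose that $(i_l),(B_l)$ is an $\varepsilon$-configuration of length $n_k$. Choose norm-one functionals $f_l\in W^*$, supported on $B_l$, with $f_l(Se_{i_l})\ge\varepsilon$. Then $\Phi_0=(f_l)_{l\le n_k}:W\to Y_k$ is a contraction vanishing on $E$.

We construct a correction, taking $\Phi_m|_L=0$ for all $m\ge1$. On blocks of type different from $k$, use Lemma 3.2. On a block of type $k$, the operator $\Phi_0U$ has at most one nonzero coordinate, by the definition of a configuration. It therefore extends with the same norm, which is at most $\eta_k$. For $m\ge1$, the operator $\Phi_mU$ vanishes on that block, because the attached tuple lies in $L$, and we extend it by zero.

The correction $\Phi:X\to Y_k$ agrees with $\Phi_0$ on $L$. With $x_l=Te_{i_l}-Se_{i_l}\in C$, we get
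$$\big(\Phi(Te_{i_l}-x_l)\big)_l=f_l(Se_{i_l})\ge\varepsilon\qquad(l\le n_k).$$
This contradicts Lemma 4.2.

**Conclusion.** By hypothesis, $(S-c)P_J$ is compact for some $c$. Replacing $T$ by $T-c$, we may assume that $T$ is compact on $\ell_1(J)$. We show that $T$ is compact.

Put $g_m=q(\iota_m-h)$ for $m=1,2$. Since $q$ is isometric on $L$,
$$\|g_1x-g_2y\|\ge\tfrac78(\|x\|+\|y\|)\qquad(x,y\in\ell_1(\lambda)).\tag{4}$$
In particular, $g_m$ is an isomorphism onto $qV_m$. By Lemma 4.3, there are operators $\Theta_m$ on $\ell_1(\lambda)$ with
$$g_m\Theta_m\approx Tg_m\approx-Tqh\qquad(m=1,2).$$
Thus $g_1\Theta_1-g_2\Theta_2$ is compact, and (4) shows that $\Theta_1$ is compact. Therefore $Tqh$ is compact. Since $qh$ is onto $X$, the open mapping theorem shows that $T$ is compact. ∎

## 5. Proof of the Main Theorem

It remains to find data satisfying the hypothesis of Theorem 4.1. We use the following criterion.

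**Lemma 5.1.** *Let $J\subseteq I$ be infinite, and let $S$ be an operator on $\ell_1(I)$. Suppose that for every $\varepsilon>0$ there is a compact set $C$ with*
$$\operatorname{dist}\big(S(e_i-e_j),\ \mathbb R(e_i-e_j)+C\big)\le\varepsilon\qquad(i,j\in J).$$
*Then $(S-c)P_J$ is compact for some scalar $c$.*

*Proof.* Fix $j_0\in J$ and $\varepsilon>0$. Compact subsets of $\ell_1(I)$ have uniformly small tails. So there are a finite set $F\ni j_0$ and scalars $c_{ij}$ such that, with $Q=P_{I\setminus F}$,
$$\|QSe_{j_0}\|\le\varepsilon,\qquad\|Q(S-c_{ij})(e_i-e_j)\|\le\varepsilon\quad(i,j\in J).$$
For $i\in J\setminus F$ put $c_i=c_{ij_0}$. Then $\|QSe_i-c_ie_i\|\le2\varepsilon$. For distinct $i,j\in J\setminus F$, it follows that
$$|c_i-c_j|\le\|c_ie_i-c_je_j-c_{ij}(e_i-e_j)\|\le5\varepsilon.$$
Taking $c$ to be any one of the $c_i$, we obtain $\|Q(S-c)P_{J\setminus F}\|\le7\varepsilon$. So $SP_J$ is within $7\varepsilon$ of $cP_J$ plus a finite-rank operator. The sum of $\mathbb RP_J$ and the compact operators is closed, and the lemma follows. ∎

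### Uncountable $\lambda$

Let $|J|=\lambda$, and choose $\Omega\subseteq\mathbb R$ of size $\aleph_1$. Put $G=\Omega\times J\times J$. For $F\subseteq\Omega$ write $G_F=F\times J\times J$, and write $G_t=G_{\{t\}}$.

By Proposition 2.3, take a separated family $(R_g)_{g\in G}$ of disjoint systems of size at most $\lambda$. Identify $g$ with the base point of $R_g$, and put
$$I=J\sqcup\bigsqcup_{g\in G}R_g.$$
Let $\mathcal A$ consist of:

* for each $n$, the direct sum $\hat a_n$ of the $n$-th operators of the systems $R_g$, extended by $0$ on $\ell_1(J)$;
* the projections $P_G$ and $P_{G_{\Omega\cap(-\infty,r)}}$, for $r\in\mathbb Q$;
* the operator $b$ with $be_{(t,i,j)}=e_i-e_j$, vanishing on the unit vectors outside $G$.

Let $\mathcal H$ consist of all finite sequences contained in a single $G_t$. Let $S$ be compatible.

**Step 1: for some $t$, the operator $P_{G_t}SP_{G_t}$ is diagonal.** The ranges of the compact operators $S\hat a_n-\hat a_nS$ are all supported on one countable set $M\subseteq I$. Choose $t\in\Omega$ such that $R_{g'}\cap M=\emptyset$ for every $g'\in G_t$. For such $g'$ and any $g\in G$, the operator $P_{R_{g'}}S|_{\ell_1(R_g)}$ is a morphism. If $g\ne g'$, its value $(Se_g)(g')$ is zero.

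**Step 2: $(\mathrm{Id}-P_{G_t})SP_{G_t}$ is compact.** By (C1), $(\mathrm{Id}-P_G)SP_G$ is compact. If $s\in\Omega\setminus\{t\}$, a rational number separates $s$ from $t$, so (C1) also shows that $P_{G_s}SP_{G_t}$ is compact.

Suppose that $P_{G\setminus G_t}SP_{G_t}$ is not compact. Then there is $\varepsilon>0$ such that $\|P_{G\setminus G_F}SP_{G_t}\|>\varepsilon$ for every finite $F\ni t$. Recursively choose $g_m\in G_t$ and pairwise disjoint finite sets $F_m\subseteq\Omega$ with
$$\|P_{G_{F_m}}Se_{g_m}\|>\varepsilon.$$
Each member of $\mathcal H$ meets at most one $G_{F_m}$. We obtain $\varepsilon$-configurations of every length, contradicting (C2).

**Step 3.** By Steps 1 and 2, there is a compact set $C$ with $Se_g\in\mathbb Re_g+C$ for all $g\in G_t$. Apply $b$, taking $g=(t,i,j)$, and use $Sb\approx bS$. This gives a compact set $C'$ with
$$S(e_i-e_j)\in\mathbb R(e_i-e_j)+C'\qquad(i,j\in J).$$
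Lemma 5.1 and Theorem 4.1 now give the required space.

### The case $\lambda=\aleph_0$

Let $J$ be countably infinite, let $G$ be the set of nonempty finite sequences of elements of $J\times J$, and put $I=J\sqcup G$. For $t\in G\cup\{\emptyset\}$, let $G_t$ be the set of one-term extensions of $t$.

Let $\mathcal A$ consist of all the projections $P_{G_t}$ and the operator $b$ defined by
$$be_{t^\frown(i,j)}=e_i-e_j,\qquad b|_{\ell_1(J)}=0.$$
Let $\mathcal H$ consist of the chains $(s|1,\dots,s|n)$, where $s\in G$ has length $n$.

Let $S$ be compatible and let $\varepsilon>0$. We claim that for some $t$,
$$\|P_{G_t\setminus\{g\}}Se_g\|\le\varepsilon\qquad\text{for all }g\in G_t.\tag{5}$$
Otherwise, start with $g_0=\emptyset$ and recursively choose $g_m\in G_{g_{m-1}}$ with $\|P_{B_m}Se_{g_m}\|>\varepsilon$, where $B_m=G_{g_{m-1}}\setminus\{g_m\}$. The sets $B_m$ are disjoint. A chain meets $B_m$ only if it first leaves the branch $(g_1,g_2,\dots)$ at level $m$, so it meets at most one of them. We obtain $\varepsilon$-configurations of every length, contradicting (C2).

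Fix $t$ as in (5). By (C1), $(\mathrm{Id}-P_{G_t})SP_{G_t}$ is compact. So there is a compact set $C$ such that $Se_g$ is within $\varepsilon$ of $\mathbb Re_g+C$ for all $g\in G_t$. Since $\|b\|\le2$ and $Sb\approx bS$, there is a compact set $C'$ such that $S(e_i-e_j)$ is within $2\varepsilon$ of $\mathbb R(e_i-e_j)+C'$ for all $i,j\in J$. Again Lemma 5.1 and Theorem 4.1 apply.

### Complex scalars

The complexification of the real space $X$ has the same density and the Schur property. Every complex-linear operator on it has the form $T_1+iT_2$, with $T_1,T_2$ operators on $X$. It is therefore a complex scalar multiple of the identity plus a compact operator. This completes the proof of the Main Theorem. ∎
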